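\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\sm}{\setminus}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\case}[1]{\smallskip\noindent{\bf Case #1:}}

\begin{document}

\title{The $k$-in-a-tree problem for all graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every fixed $k$, we give a deterministic polynomial time algorithm that takes an arbitrary graph with $k$ prescribed vertices and finds an induced tree containing them, if there is one. This was known for $k\le 3$, and for larger $k$ only in restricted classes such as graphs of girth at least $k$. The algorithm is a dynamic program. It relies on a structural theorem: a vertex that belongs to all the desired trees lies in a cutset that can be described by a bounded number of vertices.
\end{abstract}

\noindent AMS Mathematics Subject Classification: 05C85, 05C75, 05C05, 68R10

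\noindent Key words: induced tree, four-in-a-tree, $k$-in-a-tree, cutset, algorithm.

\section{Introduction}

The \emph{$k$-in-a-tree} problem asks whether a graph has an induced tree through $k$ given vertices. The case $k=3$ is a standard tool for detecting induced subgraphs. It was solved by Chudnovsky and Seymour, and later in near linear time by Lai, Lu and Thorup~\cite{llt}.

\begin{theorem}[see \cite{cs}]
Three-in-a-tree can be solved in time $O(n^4)$.
\end{theorem}

For larger $k$, the known algorithms restrict the input. Derhy, Picouleau and Trotignon~\cite{dpt} solved four-in-a-tree in triangle-free graphs, and Liu and Trotignon extended this as follows.

\begin{theorem}[see \cite{lt}]\label{th:lt}
For $k\ge3$, $k$-in-a-tree can be solved in time $O(n^4)$ in graphs of girth at least $k$.
\end{theorem}

They asked whether girth five is enough for a polynomial algorithm. For fixed $k$, the problem is also polynomial in claw-free graphs, where induced trees are paths~\cite{fklp}. It is NP-complete when $k$ is part of the input~\cite{dp}. Gomes, dos Santos, da Silva and Szwarcfiter~\cite{gsss} solved it in graphs of bounded clique-width, and showed that in general it is W[1]-hard and has no $n^{o(k)}$ algorithm under the Exponential Time Hypothesis. For general graphs, the complexity was open for each fixed $k\ge4$, see~\cite{dp,lt,llt}.

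Here we remove all assumptions on the graph. Our main result, Theorem~\ref{th:algo}, is that \emph{$k$-in-a-tree can be solved in time $n^{f(k)}$ in all graphs}, for a computable function $f$. By~\cite{gsss}, the exponent must depend on $k$ unless $\mathrm{FPT}=\mathrm{W}[1]$. Ours is very large, so Theorem~\ref{th:lt} remains faster where it applies.

The structural part is Theorem~\ref{th:cut}. Suppose that a vertex $y$ belongs to every solution. Deleting $y$ from a solution $T$ leaves two trees, each with a pending path. We grow one of these paths. When it hits the forest, it takes over one side of the path that it hits, and the other side becomes the growing path. The two trees can never be joined, so the search ends at a cutset. The difficulty is to keep the description of this cutset bounded.

Section~\ref{sec:link} sets up the search. Section~\ref{sec:round} shows that it keeps producing edges between different paths of the forest. In Section~\ref{sec:block}, two such edges are used to make a whole path unnecessary. In Section~\ref{sec:release}, this spare path allows us to discard most of the cutset. Section~\ref{sec:main} concludes and derives the algorithm.

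The search is inspired by the hopping lemma of Woodall~\cite{w}, as used by H\"aggkvist and Thomassen~\cite{ht} for cycles through given edges. Breaking cycles at vertices of degree two, as in Lemma~\ref{l:sketch}, is the idea of the linking lemma of~\cite{lt}. The principle that a solution that cannot be rerouted forces small cutsets goes back to Robertson and Seymour~\cite{rs}. Our proofs use no result from these papers.

\subsection*{Notation and conventions}

Let $G$ have $n$ vertices and let $X$ be a set of $k\ge2$ vertices. A \emph{solution} is an induced tree containing $X$. We identify induced subgraphs with their vertex sets, and $N[a]$ is the closed neighbourhood of $a$. Two sets are \emph{anticomplete} if no edge joins them. \emph{Bounded} means at most a computable function of $k$.

Let $T$ be an inclusion-minimal solution, so its leaves are in $X$. Its \emph{nodes} are the vertices of $X$ and the vertices of degree at least three. Its \emph{core} $K$ consists of the nodes and their neighbours in $T$. The components of $T\sm K$ are paths, called \emph{segments}; there are at most $2k$ of them.

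A \emph{barrier of order $c$} is a union of at most $c$ sets $N[a]\cap N[b]$, where possibly $a=b$, each containing at most $k+1$ vertices of $T$. To \emph{freeze} a vertex $p\in T$ is to add $N[p]$ to a barrier. The \emph{window} of $p$ is the set of vertices at distance at most four from $p$ in $T$.

\section{Linking a vertex to a forest}\label{sec:link}

Until the end of Section~\ref{sec:release}, we fix a minimal solution $T$ and a vertex $y$ of a segment $\sigma$, such that $y$ is in every solution and $\sigma\sm y$ has two components $\sigma_1,\sigma_2$. Let $r$ be the vertex of $K$ adjacent to $\sigma_2$.

A \emph{sketch} is a forest $F$ in $G\sm(\sigma_2\cup\{y\})$, not necessarily induced, that contains $X\cup\{r\}$ and is equipped with a family of paths of $F$ called \emph{spans}. Each span has an \emph{owner} in $F$, and we require the following.
\begin{enumerate}
\item A span has at least two vertices, all of degree at most two in $F$. It contains no owner and no vertex of $X\cup\{r\}$.
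\item Either the owner is adjacent to both ends of the span, or the span has three vertices and the owner is adjacent only to the middle one.
\item Two spans are disjoint, or one lies in the interior of the other.
\item Every edge of $G[V(F)]$ that is not in $F$ joins an owner to one of its spans.
\end{enumerate}
When an owner or a whole span is deleted, we forget the corresponding spans. When $F$ has two components, the one without $r$ is \emph{loose}.

\begin{lemma}\label{l:sketch}
No sketch is connected. If a sketch $F$ has two components and $x$ is a vertex of the loose one in no span, then $V(F)$ contains an induced forest with two components, one containing $r$ and the other $x$, that includes all vertices of $F$ outside the spans.
\end{lemma}

\begin{proof}
Suppose that $F$ is a tree. Let $B$ be a maximal span, oriented away from its owner $v$, and let $b$ be the last neighbour of $v$ in $B$. It is not the first vertex of $B$. Delete the vertices of $B$ before $b$, add the edge $vb$, and forget $B$. All spans inside $B$ are deleted, and we obtain a tree that is a sketch with fewer spans. Repeating gives a solution without $y$, a contradiction. For the second statement, add a temporary edge $xr$ and do the same.
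\end{proof}

A vertex of a sketch is \emph{special} if it is an owner, an end of a span, a vertex of $X\cup\{r\}$, or has degree different from two. It is \emph{deep} if neither it nor its neighbours in $F$ are special. A set is \emph{clear} if its vertices are deep and in no span. We use two operations.

\medskip\noindent{\bf Linking.} Let $x\notin F$ have a neighbour $q\in F$ that is a leaf or is in no span. Suppose that the other neighbours of $x$ in $F$ are interior vertices of disjoint paths of non-special vertices avoiding $q$. Add $x$ and the edge $xq$. In each of these paths, give $x$ one span: the shortest subpath containing its neighbours, or three vertices if there is only one neighbour. The result is a sketch.

\medskip\noindent{\bf Stealing.} Let $F$ have two components, and be a sketch except that a vertex $u$ of the loose component, in no span, has extra neighbours in a clear path $I=p_1\dots p_m$. Number $I$ away from $u$ if $I$ is in the loose component, and towards $r$ otherwise. We say that $u$ \emph{frees} the side of $p_1$. Let $p_s,p_t$ be the first and last neighbours of $u$. The \emph{gap} is $\{p_s,\dots,p_{t-1}\}$ if $s<t$, and the vertex preceding $p_t$ in $F$ if $s=t$. Delete the gap and add $up_t$. The result is a sketch with two components, in which the path before the gap is a pending path of the loose component.

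\medskip
A \emph{system} $J$ consists of at most one nonempty subpath, called an \emph{interval}, of each segment other than $\sigma$. A \emph{strand} is a segment with one of its two directions. To \emph{trim} a strand is to remove the first vertices, in that direction, of its interval. As long as the interval remains nonempty, each removed vertex thus belongs to one strand.

A \emph{frame} over $J$ for a vertex $x\notin T$ is a sketch with two components, in the graph where the edges between $x$ and $J$ are ignored, such that $J$ is present and clear, and $x$ is in the loose component and in no span. Suppose that $J'\subseteq J$ and that $x$ has no neighbour in the windows of the ends of $J'$. Then the frame \emph{restricts} to a frame over $J'$: give $x$ a span for each component of $J\sm J'$ in which it has neighbours.

Given a set $W$ and a barrier $\Delta$, a \emph{tip} is a vertex outside $T\cup W\cup\Delta$ with a neighbour in $W$. A triple $(W,J,\Delta)$ is a \emph{certificate} if:
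\begin{itemize}
\item $W\cap T=T\sm(J\cup\sigma_2\cup\{y\})$, and $W\sm T$ is anticomplete to $J\cup\sigma_2$;
\item $K$ and the windows of the ends of $J$ are frozen in $\Delta$;
\item every tip $x$ has a frame $F_x$ over $J$ inside $W\cup J\cup\{x\}$.
\end{itemize}
Its \emph{order} is that of $\Delta$.

\begin{lemma}\label{l:cert}
\begin{enumerate}
\item There is a certificate of bounded order.
\item If $(W,J,\Delta)$ and $(W',J',\Delta')$ are certificates, so is their \emph{union} $(W\cup W',J\cap J',\Delta\cup\Delta')$.
\item No tip of a certificate has a neighbour in $\sigma_2$.
\item If a certificate has no tip, then no component of $G\sm(\Delta\cup N[y])$ meets both $\sigma_1$ and $\sigma_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1, take $W=K\cup\sigma_1$, let $J$ consist of all segments but $\sigma$, and freeze what is required. A frame for a tip is obtained from $T\sm(\sigma_2\cup\{y\})$ by cutting the pending path $\sigma_1$ after the first neighbour of the tip. For 2, restrict the frames. For 3, restrict the frame to the empty system and join the tip to $r$ along $\sigma_2$; this is a connected sketch. For 4, all neighbours of $W$ outside $W$ are in $\Delta\cup\{y\}$.
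\end{proof}

We enlarge certificates by \emph{steps}. A step adds to $W$ a set $U$, its \emph{zone}, so that $J'=J\sm U$ is a system and the first condition on certificates is preserved. It freezes a bounded number of windows, including those of the ends of $J$ and $J'$. It must satisfy:
\begin{itemize}
\item[(P)] If a new vertex $x$ is added to $G$, with all its neighbours in $U\cup J'$, at least one in $U$, and none in these windows, then $x$ has a frame over $J'$ inside $W\cup U\cup J'\cup\{x\}$. This frame \emph{extends} the frame of an old tip, that is, the two forests agree on $W$.
\end{itemize}
A step yields a certificate: new tips get frames from (P), and the frames of the remaining old tips are restricted. The greater generality of (P) will be used in Section~\ref{sec:release}. In each step, $\Lambda$ denotes the set of vertices outside $T\cup W\cup\Delta$ that have no neighbour in $W\cup\sigma_2$. By Lemma~\ref{l:cert}, all new tips are in $\Lambda$.

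\section{Rounds}\label{sec:round}

\begin{lemma}\label{l:round}
For every set $S$ of tips there is a step, called a \emph{round on $S$}, whose zone contains $S$, and such that every component of the zone meets $S$.
\end{lemma}

\begin{proof}
Consider the induced paths that start at a vertex $v\in S$ and continue in $\Lambda$, and in which only the last vertex may have neighbours in $J$. Let $A\supseteq S$ be the set of their last vertices. For $w\in A$, adding such a path to $F_v$ gives a frame $F_w$.

On each interval where $w$ has neighbours, $w$ frees the initial side of one strand. For each strand $e$ freed by some vertex of $A$, choose such a vertex $u_e$ whose last neighbour is furthest, and trim $e$ up to two vertices past this neighbour. Let $D$ be the set of trimmed vertices and $J_0=J\sm D$. Freeze the windows of the ends of $J$ and $J_0$, and of the first and last neighbours of each $u_e$ in every interval.

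Call a vertex \emph{allowed} if it is in $J$, or is in $\Lambda$ and has no neighbour in these windows. A \emph{run} starts from the frame of some $u_e$. We let $u_e$ steal the interval of $e$, and give it one span on each other interval where it has neighbours. The \emph{tail} is the part of the interval before the gap, and the current system is $J_0$. The vertices of this tail, those of $J_0$, and those added later are \emph{movable}. The run continues by finitely many moves of three kinds.
\begin{itemize}
\item Delete the end of the tail, leaving the tail nonempty.
\item Prolong the tail by an allowed vertex with no other neighbour in the forest.
\item Add an allowed vertex $w$ that is adjacent to the end of the tail and has other neighbours in the forest, all in one current interval. Let $w$ steal this interval, and trim the freed strand up to two vertices past the last neighbour of $w$. The new tail is the maximal movable path ending just before the gap. We call $w$ a \emph{head}; it is not in $T$.
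\end{itemize}
A head is \emph{final} if no later move trims the same strand. For each strand, choose a run that trims it as far as possible (if there is any run). Let $J'$ be the intersection of $J_0$ and the last systems of the chosen runs. Let $U$ consist of $A$, $J\sm J'$, and all vertices added in these runs. Freeze the windows of the ends of $J'$, and of the first and last neighbours of each final head in the interval that it steals.

Only (P) needs a proof. Let $x$ be as in (P). We ignore its edges to $J'$. In each case below, we link $x$ to a sketch in which its other neighbours are deep. Because of the windows at the ends of $J$ and $J'$, its spans can be chosen inside $U$ and so that $J'$ stays clear.

\case1 $x$ has a neighbour $w\in A$ that has no neighbour in $J$. Cut the path defining $F_w$ after the first neighbour of $x$, and link $x$ there. From now on $x$ has no such neighbour.

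\case2 $x$ has a neighbour in $D$, say in the part of an interval $I$ trimmed for $u=u_e$. In $F_u$, give $u$ its spans on the other intervals. If $x$ is adjacent to $u$, give $u$ a span on $I$ too, and link $x$ to $u$. Otherwise let $u$ steal $I$, and let $q$ be the first neighbour of $x$ in $I$. Shorten the path before the gap, or prolong it into the gap, so that it ends at $q$. In the latter case give $u$ a span on it. Link $x$ to $q$. All this is valid because the neighbours of $x$ are at distance at least five from the first and last neighbours of $u$ in every interval.

\case3 $x$ has no neighbour in $D$, and has a neighbour $w\in A$. In $F_w$, give $w$ one span on each interval where it has neighbours. This leaves $J_0$ clear, so we can link $x$ to $w$.

\case4 $x$ has no neighbour in $A\cup D$. Then in some chosen run, $x$ has a movable neighbour outside the last system. Call a vertex \emph{exposed} if it is on the tail at some moment of this run. Consider a head $w$ with last neighbour $p_t$. If $w$ is not final, then just after the next theft on the same strand, $w,p_t,p_{t+1}$ are on the tail, and $p_{t+2}$ is on the tail or in the gap. So $x$ is adjacent to an exposed vertex, a final head, or a vertex of a gap. We use the first of the following that applies.

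(a) If $x$ has a neighbour on some tail, shorten that tail to the first neighbour of $x$, and link $x$ there.

(b) If $x$ is adjacent to a final head $w$, stop the run when $w$ is added, give $w$ a span instead of letting it steal, and link $x$ to $w$. The windows keep the neighbours of $x$ away from the ends of this span.

Otherwise, in every forest of the run, the neighbours of $x$ are within distance one of the current system. Let $q$ be the first neighbour of $x$ in the gap of a head $w$, whose first and last neighbours are $p_s,p_t$.

(c) If $q\in\{p_s,p_{t-1}\}$, then $w$ is not final, because of the windows. Just after the next theft on that strand, $q$ has a neighbour on the tail, and $q$ is not in the forest since it is not exposed. Shorten the tail to the first neighbour of $q$ and link $q$ there. Its other neighbours are deep. They are at distance at least four from the current system, since a current interval is separated from the last head before it by three vertices of $T$, none adjacent to $q$. So, choosing the spans of $q$ among the movable vertices outside this system, the neighbours of $x$ stay deep. Link $x$ to $q$.

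(d) Otherwise $q=p_j$ with $s<j\le t-2$. Just after $w$ steals, prolong the tail along the gap to $q$, give $w$ a span on it, and link $x$ to $q$.
\end{proof}

Case 1 never occurs for an actual new tip, since such a vertex would be in $A$. Note also that a new tip is a leaf of its frame.

Suppose that successive rounds are performed from $(W^0,J^0,\Delta^0)$, giving certificates $(W^j,J^j,\Delta^j)$, and that no interval disappears. A \emph{lineage} is a sequence of tips $x_0,x_1,\dots$ where $x_j$ is created in round $j$ and its frame $F_j$ extends $F_{j-1}$.

The forest $F_j\sm(W^0\cup J^j)$ is a union of disjoint paths, called \emph{lanes}. One lane starts at $x_0$, and one starts at the first vertex of each strand in $J^0$ (it is empty while the strand is untrimmed). One lane ends at $x_j$, and one ends just before the first vertex of each strand in $J^j$. Indeed, a theft just exchanges the destinations of two lanes. Later rounds only prolong the lanes of $F_j$, and keep its spans.

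\begin{lemma}\label{l:lanes}
In a lineage, the following hold.
\begin{enumerate}
\item A span created in round $j$ lies in the part of a lane added in round $j$. Its owner is on another lane, and is $x_{j-1}$ or is added in round $j$. One of these two lanes is the lane of $x_{j-1}$ or of $x_j$.
\item Of any two consecutive rounds, at least one creates a span.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement follows from the construction. An owner is a vertex of $A$ on the lane of $x_{j-1}$, or is $x_j$ or its neighbour, or is the head in Case~4(d), whose span is on the lane of $x_j$. No owner has a span on its own lane, because we link at first neighbours and steal at last neighbours.

Suppose that rounds $j$ and $j+1$ create no span. Then $F_j\sm x_j$ is the forest of a run of round $j$, and the only neighbour of $x_j$ in it, outside $J^j$, is the end of the tail. In round $j+1$, the frame is extended by a path from $x_j$ to a vertex $u$ that has neighbours in exactly one interval of $J^j$. The vertices of this path were allowed in round $j$, and those other than $x_j$ have no neighbour in $W^j$. So the run can be continued along this path, with $u$ as a head. It then trims a vertex of $J^j$, contradicting the choice of the runs.
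\end{proof}

\section{Blocks}\label{sec:block}

In this section we perform a bounded sequence of steps, called a \emph{block}. We abandon it as soon as an interval disappears or no tip is left. In describing it, we assume that neither happens.

Let $x_a$ be a tip created by a round, with frame $F_a$, and let $(W^a,J^a,\Delta^a)$ be the certificate at that time. We call $F_a\sm x_a$ a \emph{past}. Represent each strand of $J^a$ by the vertex of $T$ just before its first vertex. The components of $F_a\sm(J^a\cup\{x_a\})$ then define a partition of the set formed by $X$, $r$ and these strands. This is the \emph{state} of the past. The number of states is bounded.

A sketch or frame $F$ \emph{rests} on this past if it agrees with it on $W^a$, no vertex of $F\sm(W^a\cup T)$ has a neighbour in $W^a$, and all other spans avoid $W^a$. We call $F\sm W^a$ its \emph{slab}. Suppose that another past has the same state, and comes from a certificate whose set $W$ is included in $W^a$. Then we may \emph{exchange the pasts}, that is, replace $F\cap W^a$ by the part of the other past in $W^a$. No extra edge appears. Since the states agree, the result is a forest with the same connections between $X$, $r$ and the slab. It contains all vertices of $T$ trimmed between the two times.

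A tip $x$ is \emph{free}, with \emph{home} strand $e$, if it is a leaf of a frame $F$ that rests on a past, and:
\begin{itemize}
\item $x$ is joined, in the slab minus $J$, to the vertex just before $e$;
\item every other strand is still reached by a lane: the part of the slab minus $J$ that leads to it is a path (possibly empty), not containing $x$, that starts at the first vertex of a strand of $J^a$.
\end{itemize}
Restricting the frame preserves these properties.

\begin{lemma}\label{l:free}
After a bounded number of rounds, the first of which is on all tips, every tip is free, with a past created during these rounds.
\end{lemma}

\begin{proof}
Consider a lineage $x_0,\dots,x_b$ with the following property. For some $1\le a<b$, the tips $x_a,x_b$ are on the same lane $\lambda$. There are another lane $\mu$, and two maximal spans $B_1,B_2$ created after round $a$, in this order on one of $\lambda,\mu$. Their owners $v_1,v_2$ are distinct, in this order on the other lane, and different from $x_a,x_b$.

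We claim that $x_b$ is free. In its frame, join $v_1$ to its first neighbour in $B_1$ and $v_2$ to its last neighbour in $B_2$. Delete the part of the lane strictly between these two neighbours, and forget $B_1,B_2$. By maximality, every other span is untouched or wholly deleted. If $\mu$ was in the component of $r$, then deleting $x_b$ gives a connected sketch, a contradiction. So $\mu$ was loose, and we have created exactly one cycle. Since $\lambda$ was a pending path, this cycle contains the path that starts at $x_a$ and follows $\lambda$ until it reaches $v_1$. Delete this path, except $v_1$. We obtain a frame resting on $F_a\sm x_a$, in which $x_b$ is joined to the end of $\mu$ and the other lanes are unchanged. This proves the claim, the home being the strand where $\mu$ ends.

Now perform each round on all tips not yet found free by this claim. By Lemma~\ref{l:lanes}, a lineage gets a new maximal span in one of any two consecutive rounds. Label such a span by its lane, the lane of its owner, and one of these two that is the lane $\lambda$ of the tip just before or just after the round. There are at most $4k+1$ lanes. So a long enough lineage has rounds $2\le j_1<j_2<j_3<j_4$, no two consecutive, with the same label. The spans of rounds $j_2,j_3$ then give the property above, for some $a\in\{j_1-1,j_1\}$ and $b\in\{j_4-1,j_4\}$. Hence lineages have bounded length.
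\end{proof}

A free tip is a \emph{source} if it has no neighbour in the intervals other than that of its home strand.

\begin{lemma}\label{l:strand}
Let $e$ be the home of a source, and let $P$ be its interval. There is a step that trims only $e$, after which no old source with home $e$ is a tip, and every new tip has a neighbour in $J\sm P$. The frame of a new tip is obtained from that of a source $v$ by replacing $v$ and an initial part of $P$. Every component of the zone contains a source or the first vertex of $P$.
\end{lemma}

\begin{proof}
Let $P=p_1\dots p_m$; if $m=1$ we trim it and abandon the block. We consider only sources with home $e$. Let $H$ be the graph induced by $P$, the sources, and the vertices of $\Lambda$ with no neighbour in $J\sm P$, together with a new vertex $o$ adjacent to $p_1$ and to the sources. For $t\ge2$, let $U_t$ be the component of $H\sm N[\{p_t,\dots,p_m\}]$ containing $o$. It contains $p_1,\dots,p_{t-2}$.

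Below, $x$ is a vertex of $H$, or a new vertex adjacent to neither $o$ nor $p_1$. An \emph{$(x,t)$-tree} is an induced tree containing $o,x,p_t$ and at most one source. A pair $(t,u)$ is \emph{good} if:
\begin{itemize}
\item $u$ has a neighbour in $U_t$, and its last neighbour in $P$ is $p_t$;
\item every $x\notin U_t\cup P$ that has a neighbour in $U_t$ and is not adjacent to $p_t$ has an $(x,t)$-tree made of $x$, $p_t$, vertices of $U_t$, and one of $p_{t-1},u$.
\end{itemize}
The pair $(2,p_1)$ is good, because $p_1$ is frozen.

Let $(t,u)$ be good and let $Z$ be the window of $p_t$. Let $B$ be the union of the components of $H\sm(U_t\cup N[Z\cup\{p_t,\dots,p_m\}])$ that contain a neighbour of $u$. It is anticomplete to $U_t$. Suppose that some $u'\in H\sm P$ has a neighbour in $U_t\cup B\cup\{u\}$, has no neighbour in $Z$, and has a last neighbour $p_{t'}$ in $P$ with $t'>t$. So $t'\ge t+5$. We show that $(t',u')$ is good.

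If $u'$ has a neighbour in $U_t$, let $\Pi$ be a shortest path from $o$ to $u'$ through $U_t$, and let $R$ be the $(u',t)$-tree given by goodness. Otherwise, let $\Pi$ be a shortest path from $o$ to $u$ through $U_t$ followed by a shortest path from $u$ to $u'$ through $B$, and let $R=\Pi\cup\{p_t\}$. In both cases $p_t$ is a leaf of $R$. Call its neighbour $v$; in the second case $v=u$.

Put $M=\{p_t,\dots,p_{t'-1}\}$ and $Y=U_t\cup R\cup M$. Note that $U_{t'}$ contains $U_t$, $B$, $u$ and $p_1,\dots,p_{t'-2}$. Let $x$ be a vertex for which an $(x,t')$-tree is required. Let $Q$ be a shortest path in $U_{t'}\cup\{x\}$ from $x$ to a vertex $z$ with a neighbour in $Y$. Then $Q$ avoids $Y$ and is anticomplete to $p_{t'}$, and $Q\sm z$ is anticomplete to $Y$. The tree consists of $Q$, $p_{t'}$, and the vertices listed in the relevant case.

\case1 $z$ has a neighbour in $U_t$. If $z$ has a neighbour in $M$, take a shortest path from $o$ to $z$ through $U_t$, and the part of $M$ from the last neighbour of $z$ onwards. If not, then $z=x$, since otherwise $z$ would be in $U_t$. Take the $(x,t)$-tree and $M$. From now on $z$ has no neighbour in $U_t$.

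\case2 $u'$ is the only neighbour of $z$ in $\Pi$. Take $\Pi$.

\case3 $z$ has no neighbour in $\Pi\sm v$. Let $q$ be its first neighbour on the path $vp_t\dots p_{t'-1}$. If $q=p_{t'-1}$, take a shortest path from $o$ to $v$ through $U_t$, and $M$. Otherwise, if $u'$ has a neighbour among $p_t,\dots,q$, take $\Pi$ and the part of $P$ from the last such neighbour to $q$. Otherwise take $R\sm p_t$ and the path from $v$ to $q$.

\case4 none of the above. Then $\Pi$ is of the second kind, and $z$ has a neighbour in $\Pi$ after $u$ and one before $u'$. Let $\Pi'$ be the part of $\Pi$ from $o$ to the first neighbour of $z$. If $z$ has no neighbour in $M$, take $\Pi'\cup M$. If its last neighbour in $M$ is $p_j$ with $j>t$, take $\Pi'\cup\{p_j,\dots,p_{t'-1}\}$. Otherwise, let $p_j\in\{p_{t-1},p_t\}$ be its first neighbour in $P$. Take $o,p_1,\dots,p_j$ and the part of $\Pi$ from the last neighbour of $z$ to $u'$.

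\smallskip
So $(t',u')$ is good. Repeat until there is no vertex $u'$, and take
\[U=(U_t\sm o)\cup B\cup\{u,p_1,\dots,p_{t+2}\}.\]
Freeze $Z$ and the windows of the ends of the old and new systems. A vertex $x$ as in (P) has an $(x,t)$-tree. This follows from goodness if $x$ has a neighbour in $U_t$. Otherwise take a path from $o$ to $u$ through $U_t$, a path from $u$ to $x$ through $B$, and $p_t$.

Take the frame of the source in this tree, or of any source if the tree has none. Replace the source and $p_1,\dots,p_t$ by the tree minus $o$. The source was a leaf, and its neighbour is joined outside $J$ to the vertex before $p_1$. So this component plays the role of $o$, and the result is a frame for $x$.

Finally, a vertex of $H\sm P$ with a neighbour in $U_t\cup B\cup\{u\}$ and none in $Z$ is in $U_t\cup B$, since there is no vertex $u'$. So no source remains a tip, and no new tip is in $H$.
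\end{proof}

We now define a block. First perform the rounds of Lemma~\ref{l:free}. Then treat each strand $e$ in turn. Apply Lemma~\ref{l:strand} if $e$ is the home of a source. Call \emph{ripe} the tips that this creates and the remaining free tips with home $e$, and perform a round on the ripe tips. The tips created by this round are left for the next block. Thus \emph{every tip at the end of a block has a frame that rests on a past of this block}.

A ripe tip $x$ has a neighbour in an interval $I$ other than that of $e$. In its frame, let $x$ steal $I$, and give it spans on the other intervals. The path before the gap is the end of a lane $\nu$, which starts at the first vertex of some strand $e_0$ of $J^a$. Delete $\nu$. We call the resulting sketch a \emph{gadget for $e_0$}. It rests on a past of the block, and the system at the end of the block is clear in it. After an exchange of pasts, \emph{the vertices trimmed from $e_0$ between the two times form a pending path of the loose component}.

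Consider consecutive blocks. A \emph{link} from a strand $e$ to a strand $e'$ is an induced path outside $T$, with interior anticomplete to $T$, whose first vertex has a trimmed neighbour on $e$ and whose last vertex has one on $e'$. If these two vertices are distinct, we require that no strand contains neighbours of both. A \emph{witness} for a strand $f$ at block $j\ge3$ consists of distinct strands $e_0,\dots,e_d=f$, a gadget for $e_0$ from block $j-1$, and for each $i$ a link from $e_{i-1}$ to $e_i$ in the zones of blocks $j-1$ and $j$. Its \emph{type} is the sequence $e_0,\dots,e_d$ with the state of the past of the gadget. We say that it \emph{occupies} blocks $j-2$, $j-1$ and $j$.

\begin{lemma}\label{l:witness}
A strand trimmed in block $j\ge3$ has a witness at block $j$. The vertices outside $T$ of its links and of the slab of its gadget have no neighbour in the set $W$ or the frozen windows at the start of block $j-2$, nor in the system at the end of block $j$.
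\end{lemma}

\begin{proof}
By Lemmas~\ref{l:round} and~\ref{l:strand}, every vertex in a zone of block $j$ is joined, within these zones, to a tip left by block $j-1$. (The first vertex of $P$ in Lemma~\ref{l:strand} is adjacent to the end of a lane built in the same block.) Such a tip is joined within the zones of block $j-1$ to a ripe tip, and hence along $\nu$ to the strand $e_0$ of a gadget. So these zones contain a path from $e_0$ to the given strand. Consider its vertices outside $T$ that have neighbours in $T$. Each is a link between any two strands where it has neighbours. Two consecutive ones have neighbours on a common strand or are the ends of a link. A shortest sequence of links gives the witness.

The second statement holds because every vertex outside $T$ in the zones of blocks $j-1,j$ belonged to $\Lambda$ at a step of block $j-2$ or later, and belongs to $W$ at the end of block $j$.
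\end{proof}

In particular, if two witnesses occupy disjoint blocks, then these two sets of vertices are anticomplete, and along each strand the neighbours of the later one come at least five vertices after those of the earlier one.

\section{Reducing the barrier}\label{sec:release}

Choose a bounded $m_0$ so large that a strand trimmed in $m_0$ blocks of a range of consecutive blocks has $8k$ witnesses of one type, occupying disjoint blocks of the range other than the first. A \emph{series} is a sequence of $(m_0+1)^{4k+1}$ consecutive blocks, none abandoned. Its \emph{pattern} records which segments have an interval, which states occur for its pasts, and which types have $8k$ witnesses occupying disjoint blocks. The number of patterns is bounded.

The point of the next lemma is that the bound does not depend on what was frozen between the two series.

\begin{lemma}\label{l:release}
There is a bounded $c_0$ with the following property. Let a series end with $(W_0,J_0,\Delta_0)$, of order $c$. Let a second series with the same pattern start from $(W,J,\Delta)$, where $W_0\subseteq W$ and everything frozen in $\Delta_0$ is frozen in $\Delta$. Then some certificate of order $c+c_0$ trims some strand further than $J$ does, possibly removing its whole interval.
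\end{lemma}

\begin{proof}
The second series has a range of blocks $b,\dots,b'$ in which every strand is trimmed in no block or in at least $m_0$ blocks. Indeed, while some strand fails this, pass to a longest subrange in which it is not trimmed. This happens at most $4k$ times, and each time divides the length by at most $m_0+1$. Call \emph{active} the strands trimmed in the range. There is one, since a round on all tips that trims nothing leaves no tip.

Let $J_b$ be the system at the end of block $b$. The \emph{middle} $M(f)$ of an active strand $f$ is its part of $J_0\sm J_b$. Consider the slabs of the frames of the tips at the end of block $b$, and let $Z$ be the set of their vertices outside $T$, these tips excluded. All neighbours of $Z$ in $T$ are in the middles. Every component of $G[Z]$ has such a neighbour, because the tips are leaves and a slab is attached to its past only through $T$.

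Obtain $J^*$ from $J_0$ by trimming each active strand as far as it is trimmed at the end of block $b'$, and then trimming four more vertices from every strand. Let $W^*$ consist of $W_0$, $Z$, $J_0\sm J^*$, and the zones of blocks $b+1,\dots,b'$. Let $\Delta^*$ be $\Delta_0$, together with the windows frozen in blocks $b,\dots,b'$, the windows of the ends of $J^*$, and a bounded number of sets defined next.

\medskip\noindent{\bf Making a middle loose.} Let $f$ be active. It has $8k$ witnesses of one type in the blocks $b+1,\dots,b'$, which we call \emph{late}, and $8k$ of the same type in the first series, which we call \emph{early}. They occupy disjoint blocks. Let $e_0,\dots,e_d=f$ be their sequence of strands, so $d<4k$. Split the late witnesses into two families of $4k$, and consider one family.

Take the gadget of its last witness, and exchange its past for that of the first early witness. The vertices trimmed between these two pasts are now all present, and those of $e_0$ form a pending path of the loose component.

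For $i=1,\dots,d$, consider the first unused early witness and the last unused late witness, and their links from $e_{i-1}$ to $e_i$. Inductively, the part of $e_{i-1}$ between the previously used witnesses is a pending path of the loose component, and the corresponding part of $e_i$ is intact. So either link can be attached to the pending path, after cutting this path at the first neighbour of the link. The last vertex of the link can then steal on $e_i$. The side that it frees is the same for both links, and the two links meet $e_i$ on opposite sides of the remaining witnesses. Choose the link that frees the side containing the part between them, and declare both witnesses used. By Lemma~\ref{l:witness}, the other neighbours of the link in the forest are deep vertices of $T$. Its ends receive one span on each strand concerned; distinct ends have no strand in common. So we have a sketch, and the induction continues.

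Let $M'(f)$ be $M(f)$ without its first two vertices and with the next two vertices of the strand. (We need this construction only when $M(f)$ extends beyond the window of its first vertex.) Cut the final pending path so that it ends with $M'(f)$, in one direction or the other. Apply Lemma~\ref{l:sketch} with its end as $x$. Then repeatedly delete leaves, keeping $X$, $r$, $M'(f)$, and the vertices within distance two of $J^*$ in $T$. We obtain an induced forest $\Phi\subseteq W^*\cup J^*$ with two components and a bounded number of leaves. In it, $M'(f)$ is a pending path of the loose component and $J^*$ is clear. For every other active strand $e$, the path $M'(e)$ is absent, or is present with all its vertices of degree two.

The two families give two forests $\Phi_1,\Phi_2$. Let $K_i$ be the set of vertices of $\Phi_i$ that are not deep; it is bounded. Freeze $(K_1\cup K_2)\cap T$ in $\Delta^*$. Also add $N[a_1]\cap N[a_2]$ for all $a_1\in K_1$ and $a_2\in K_2$ outside $T\cup W_0$. These sets avoid $T$, by Lemma~\ref{l:witness}. Doing this for every active $f$ completes the definition of $\Delta^*$.

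\medskip\noindent{\bf Frames.} It remains to find a frame for every tip $x$ of $(W^*,J^*,\Delta^*)$.

\case1 $x$ has a neighbour in $W_0$. Restrict its frame over $J_0$.

\case2 $x$ has no neighbour in $W_0$, but has one in $Z$ or in a middle. Let $Q$ be a shortest path in $Z\cup\{x\}$ from $x$ to a vertex $z$ with a neighbour in a middle, say $M(f)$. Since $x\notin\Delta^*$, for one of the two forests $\Phi_i$ built for $f$, all neighbours of $x$ in $\Phi_i$ are deep. By Lemma~\ref{l:witness}, $Z$ is anticomplete to the late witnesses outside $T$. It is also anticomplete to $W_0$ and to the windows of the ends of $J_0$.

Cut $M'(f)$ at the first neighbour of $z$ along this pending path, and link $z$ there. If $z\ne x$, choose the spans of $z$ inside the paths $M'(e)$, add the interior of $Q$, and link $x$. Its neighbours are still deep, since they avoid the middles and the windows of the ends of $J_0$ and $J_b$. In both cases we ignore the edges between $x$ and $J^*$, and the windows allow us to keep $J^*$ clear. This is a frame for $x$.

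\case3 $x$ has no neighbour in $W_0$, $Z$ or the middles. Consider the first step of blocks $b+1,\dots,b'$ whose zone $U$ contains a neighbour of $x$, and let $J'$ be the system after it. Apply (P) to a copy of $x$ that keeps only its neighbours in $U\cup J'$. The resulting frame descends from the frame of a tip at the end of block $b$, so it rests on a past of block $b$. Exchange this past for one with the same state from the first series.

The frame now lies in $T\cup W_0\cup Z$ and the zones from block $b+1$ up to $U$, apart from the copy of $x$. So the only neighbours of $x$ in it that the copy lacks are on inactive strands, and they are in $J^*$. These parts of $J^*$ are clear in the new past. Replacing the copy by $x$ and restricting gives a frame over $J^*$.

\smallskip
So $(W^*,J^*,\Delta^*)$ is a certificate. Its order exceeds $c$ by a bounded amount, and it trims every active strand further than $J$ does.
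\end{proof}

\section{The main result}\label{sec:main}

\begin{theorem}\label{th:cut}
There is a computable function $g$ with the following property. Let $T$ be a minimal solution, and let $y$ be a vertex of a segment $\sigma$ that belongs to every solution. Then there is a barrier $\Delta$ of order $g(k)$, containing $K\cup\{y\}$, such that no component of $G\sm\Delta$ meets $\sigma$ on both sides of $y$.
\end{theorem}

\begin{proof}
We may assume that $\sigma\sm y$ has two components. By Lemma~\ref{l:cert}, it suffices to find a certificate of bounded order with no tip. Start with any certificate of bounded order and repeat the following.

Try to perform a series. If no tip is left at some moment, stop. If an interval disappears, start again from the current certificate; this happens at most $2k$ times. Otherwise, let $c$ be the order at the end of the series. For each strand, choose among all certificates of order $c+c_0$ one that trims it furthest, a missing interval counting as furthest. Continue with the union of these certificates and the current one.

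By Lemma~\ref{l:release} and this choice, no two completed series have the same pattern. So we stop after a bounded number of repetitions. Each multiplies the order by at most $4k+1$ and adds a bounded amount.
\end{proof}

\begin{theorem}\label{th:algo}
There are a computable function $f$ and a deterministic algorithm that, given any graph $G$ and $k$ vertices of $G$, outputs in time $n^{f(k)}$ an induced tree containing them or reports that there is none.
\end{theorem}

\begin{proof}
Let $V(G)=\{1,\dots,n\}$, and give vertex $v$ weight $2^v$. Distinct sets have distinct weights. We may assume $g=g(k)\ge2k$. Put $c=4kg$ and $h=k(k+1)(2c+1)$.

A \emph{query} consists of an integer $1\le t\le n+1$, a union $\Delta$ of at most $2c+1$ sets $N[a]\cap N[b]$, two sets $Z,Z'$ of at most $h$ vertices, and at most $h$ pairs of possibly equal vertices. An \emph{answer} is a subset of
\[\{1,\dots,t-1\}\sm\bigl(\Delta\cup(N(Z)\sm Z')\bigr)\]
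that induces a disjoint union of paths whose ends are the given pairs.

The algorithm stores, for each query, the lightest answer found so far. In one \emph{pass}, it considers every query and every union $S$ of at most two previously stored sets and at most $h$ vertices. If $S$ induces a forest, then $S$ includes at most one answer to the query. This answer is computed, and stored if it is an improvement. After $4k(n+2)^2$ passes, the algorithm tests whether some such union $S$ is a solution. This takes time $n^{O(h)}$, and any output is correct.

Suppose that a solution exists, and let $T$ be the lightest one. We show that the algorithm succeeds. Since $|K|\le h$, we may assume that $T$ has a segment. Let $G_t$ be induced by $T\cup\{1,\dots,t-1\}$, and call its vertices $v\ge t$ \emph{heavy}. Every heavy vertex is in every solution of $G_t$, since a solution missing it would be lighter than $T$.

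A \emph{$(t,d)$-piece} is a set $T\cap R$, where $R$ has no heavy vertex and is a union of components of $G_t\sm\Delta$, for a barrier $\Delta\supseteq K$ of order $d$.

We claim that for $d\le2c+1$, such a piece $P$ is the lightest answer to a query. Take $t$, $\Delta$, $Z=T\cap\Delta$, $Z'=T\cap N(Z)$, and the pairs of ends of the components of $P$. Then $P$ is an answer. Any answer $P'$ lies in $R$, so it is anticomplete to $T\sm(P\cup Z)$. Its vertices with neighbours in $Z$ lie in $Z'\cap R$, so they are among the prescribed ends. Hence $(T\sm P)\cup P'$ is a solution, and the claim follows from the choice of $T$.

So such a piece is never discarded once it is stored for its query; we then say that it is \emph{found}. Since all subsets of $T$ induce forests, it is found in the next pass if it is covered by two found pieces and $h$ vertices of $T$.

We prove by induction on $t$ that all $(t,c)$-pieces are found. For $t=1$ they are empty. Assume the statement for $t$. Let $\sigma$ be a segment, with heavy vertices $y_1,\dots,y_m$ in this order. Let $\Delta_i$ be the barrier given by Theorem~\ref{th:cut} for $y_i$ in $G_t$. Let $A_i$ be the union of the components of $G_t\sm\Delta_i$ that meet $\sigma$ before $y_i$. Let $\Delta_0=\Delta_{m+1}$ be obtained by freezing the nodes, and put $A_0=\emptyset$ and $A_{m+1}=G_t\sm\Delta_0$. The \emph{cells} of $\sigma$ are the sets
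\[C_i=A_{i+1}\sm(A_i\cup\Delta_i),\qquad 0\le i\le m.\]
Each is a union of components of $G_t\sm(\Delta_i\cup\Delta_{i+1})$, and contains no heavy vertex of $\sigma$. Number the segments $1,\dots,l$. For any choice of a cell $C^j$ of each segment $j$, the set $T\cap C^1\cap\dots\cap C^l$ is therefore a $(t,c)$-piece, and it is found.

Let $P$ be a $(t+1,c)$-piece. Let $P'=P\sm N[t]$ if the vertex $t$ is in $T$, and $P'=P$ otherwise. Then $P'$ is a $(t,c+1)$-piece. We show, for $j=l,\dots,0$, that all sets $P'\cap C^1\cap\dots\cap C^j$ are found. These sets, and the intersections used below, are $(t,2c+1)$-pieces. For $j=l$, they are included in found pieces. To pass from $j$ to $j-1$, put $Q=P'\cap C^1\cap\dots\cap C^{j-1}$. With the notation above for segment $j$,
\[Q\cap A_{i+1}\ \subseteq\ (Q\cap A_i)\cup(Q\cap C_i)\cup(T\cap\Delta_i).\]
So $Q\cap A_1,\dots,Q\cap A_{m+1}=Q$ are found in turn. Hence $P'$ is found, and then $P$. Going from $t$ to $t+1$ takes at most $2k(n+1)+2$ passes.

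Finally, $T\sm K$ is an $(n+1,c)$-piece. It is found, so $T$ is among the sets tested at the end.
\end{proof}

\noindent{\bf Remark:} The function $f$ comes from counting patterns, and we made no attempt to optimize it. We do not know whether time $n^{O(k)}$, which would match the lower bound of~\cite{gsss}, can be achieved.

\end{document}
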